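\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{rem}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{\mathrm{id}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\OB}{\mathcal{OB}}
\newcommand{\CB}{\mathcal{CB}}
\newcommand{\fW}{{}^f W}
\newcommand{\uN}{\underline N}
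\newcommand{\tmu}{\tilde\mu}

\begin{document}
\title{Ascending chains of tensor ideals in Brauer categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic $p\neq 2$, the Brauer category with parameter $\delta$ is shown to be locally noetherian if and only if $p=0$ or $\delta\notin\F_p$. In the remaining cases it has an infinite strictly ascending chain of tensor ideals. So does the oriented Brauer category with parameter $4$, in every positive characteristic. Three finiteness theorems of characteristic zero therefore fail in characteristic $p$. The group algebra of the finitary symmetric group does not satisfy the ascending chain condition on two-sided ideals. For odd $p$, the twisted commutative algebras $\Sym(\Sym^2)$ and $\Sym(\bigwedge^2)$ are not noetherian. There is a system of multilinear identities of associative algebras which has no finite basis. The chains are constructed for quantum groups at roots of unity, using affine Kazhdan--Lusztig polynomials, and are then reduced modulo $p$.
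\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $\Bbbk$ of characteristic $p\geq 0$. Categories and functors are $\Bbbk$-linear unless another ground ring is named.

Gao, Rui and Song \cite{GRS} study the locally unital algebras $A$ attached to Brauer, oriented Brauer and Kauffman categories and to their cyclotomic versions. They prove that the category $A$-lfdmod of locally finite dimensional modules is upper finite fully stratified in the sense of Brundan and Stroppel \cite{BS}, and they use it to categorify modules over classical limits of coideal algebras. This categorification has since been developed further; see \cite{BSW,GRS2}. In such a category an indecomposable projective module has a finite standard filtration, but a standard module may have infinite length. The basic finiteness question is then whether $A$ is locally noetherian. This decides whether the finitely generated modules form a Serre subcategory, and it would guarantee that they can be resolved by the finitely generated projective modules on which the categorification is built. For the Brauer category in characteristic zero the answer is yes, by a theorem of Nagpal, Sam and Snowden \cite{NSS}; see also \cite{SS}. To our knowledge the modular case has been open.

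The first main result of this paper settles it. For $p\ne2$, the Brauer category $\cB(\delta)$ is locally noetherian if and only if $p=0$ or $\delta\notin\F_p$. In every other case it has an infinite strictly ascending chain of tensor ideals (see Theorem~\ref{brauer}). The second main result is that the oriented Brauer category $\OB(4)$ has such a chain for every $p>0$ (see Theorem~\ref{oriented}). The same happens for certain cyclotomic Brauer categories, and in characteristic zero for certain Kauffman categories at roots of unity (see Corollary~\ref{others}).

These chains give negative answers to three further finiteness problems in characteristic $p>0$.

The first concerns the finitary symmetric group $S_\infty$. Formanek and Lawrence \cite{FL} proved that $\Bbbk S_\infty$ satisfies the ascending chain condition on two-sided ideals when $p=0$. The modular ideal lattice has been studied in \cite{Za,BK,Co3}. We prove that the condition fails for every $p>0$ (see Theorem~\ref{sinfty}).

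The second is the noetherianity problem for twisted commutative algebras. The algebras $\Sym(\Sym^2)$ and $\Sym(\bigwedge^2)$, and their bivariate analogue, are noetherian when $p=0$ \cite{NSS}. Their spectra are noetherian in every characteristic by Draisma's theorem \cite{Dr}. Ganapathy \cite{Ga} found an infinite ascending chain of $GL$-stable ideals for skew-symmetric matrices when $p=2$. We construct chains generated by multilinear polynomials, for generic matrices for every $p>0$, and for symmetric and skew-symmetric matrices for every odd $p$ (see Theorem~\ref{tca}).

The third is Specht's problem for multilinear identities. Kemer \cite{Ke} proved that every system of identities of associative algebras has a finite basis when $p=0$. The counterexamples of Belov, Grishin and Shchigolev for $p>0$ \cite{Be,Gr,Sh} are not multilinear, and we know of no earlier multilinear one. We obtain one for every $p>0$, inside the variety defined by the multilinear identities of $4\times4$ matrices (see Theorem~\ref{specht}).

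We now describe the argument. Tensor ideals are the same as submodules of the projective module $P=\Hom(\one,?)$ \cite{Co1}. By classical invariant theory, it suffices to find a chain of submodules of $P$ for the tilting modules of $SO_{2n+1}$ or $SL_4$. We deform these to tilting modules for a quantum group at a root of unity whose order is a large power of $p$. A strictly ascending chain for the quantum group reduces to a strictly ascending chain modulo $p$, so no modular character formula is needed. For the quantum group, $P$ has a filtration of Jantzen type, as in Andersen's work \cite{An1}. We show that this filtration is finite. Its sections are self-dual, so if $P$ were noetherian then it would have finite length. By Soergel's character formula \cite{So1,So2}, the composition multiplicities of $P$ are the values $n_{e,y}(1)$ of antispherical Kazhdan--Lusztig polynomials. We prove that infinitely many of these are non-zero.

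The last step is modelled on Lusztig's discovery \cite{Lu4} that the $W$-graph of type $\tilde B_2$ is not locally finite, and we do not claim that the leading coefficients computed below are all new. The lattice of tensor ideals of quantum tilting modules is studied by Coulembier, Etingof and Ostrik \cite{CEO}, and we likewise claim no priority for the fact that it can be infinite. Our contribution is the passage from these phenomena to ascending chains in characteristic $p$, with the consequences above. The noetherianity problem for general twisted commutative algebras in characteristic zero is not touched by this method. We also leave open the Brauer category for $p=2$, other parameters in the oriented case, and general cyclotomic parameters.

Section~2 contains the general facts on locally noetherian algebras that we need. Section~3 is the Kazhdan--Lusztig calculation. In section~4 we construct the chains for tilting modules, and in section~5 we transfer them to Brauer categories. The three applications are in section~6.

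\section{Locally noetherian categories}

Let $\mathcal A$ be a small category, linear over some field, with finite dimensional morphism spaces. Let $A=\bigoplus_{a,b}\Hom_{\mathcal A}(a,b)$ be its locally unital algebra. A left $A$-module $M$ is the same as a linear functor from $\mathcal A$ to vector spaces, and we write $M(a)=1_aM$. We call $A$, or $\mathcal A$, \textit{locally noetherian} if each $A1_a$ is a noetherian module. Equivalently, submodules of finitely generated modules are finitely generated.

\subsection{Tensor ideals and composition factors}
If $\mathcal A$ is monoidal with unit object $\one$, we put $P=A1_{\one}=\Hom_{\mathcal A}(\one,?)$.

\begin{Lemma}[{\cite[Theorem~3.1.1]{Co1}}]\label{ideals}
Suppose that $\mathcal A$ is rigid and braided. Then $\mathcal I\mapsto \mathcal I(\one,?)$ is an isomorphism from the lattice of tensor ideals of $\mathcal A$ to the lattice of submodules of $P$.
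\end{Lemma}

A module $M$ extends uniquely to the additive Karoubi envelope of $\mathcal A$.

\begin{Lemma}\label{length}
If $M$ has finite length, then $M(T)\neq0$ for only finitely many isomorphism classes of indecomposable objects $T$ of the Karoubi envelope.
\end{Lemma}
\begin{proof}
The projective module $\Hom(T,?)$ has local endomorphism algebra, and so it has a unique simple quotient $L_T$, which determines $T$. For a simple module $L$, Yoneda's lemma shows that $L(T)\ne0$ only if $L\cong L_T$. Evaluation at $T$ is exact, and the result follows.
\end{proof}

\subsection{Lattices}
Let $S$ be a discrete valuation ring with uniformizer $t$. Let $\mathcal A_S$ be an $S$-linear category whose morphism spaces are free of finite rank. A \textit{lattice} is an $\mathcal A_S$-module $M$ such that each $M(a)$ is free of finite rank over $S$.

\begin{Prop}\label{jantzen}
Let $\sigma$ be an anti-involution of $\mathcal A_S$ fixing all objects, and let $M$ be a lattice. Suppose that the $M(a)$ carry symmetric bilinear forms such that
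\begin{itemize}
\item[(1)] $(xf,g)=(f,\sigma(x)g)$ for all morphisms $x$;
\item[(2)] there is an integer $h$ such that, for every object $a$ and every $f\in M(a)\setminus tM(a)$, some $g\in M(a)$ satisfies $(f,g)\notin t^{h+1}S$.
\end{itemize}
If $M/tM$ is noetherian, then it has finite length.
\end{Prop}
\begin{proof}
Let $F^j(a)$ be the image in $M(a)/tM(a)$ of $\{f\mid (f,M(a))\subseteq t^jS\}$. By (1) each $F^j$ is a submodule. We have $F^0=M/tM$, and $F^{h+1}=0$ by (2).

By the elementary divisor theorem, $M(a)$ has bases $\{f_i\}$ and $\{g_i\}$ with $(f_i,g_k)=\delta_{ik}t^{m_i}$. The space $F^j(a)$ is spanned by the images of the $f_i$ with $m_i\ge j$, and also by the images of the $g_i$ with $m_i\geq j$. Hence $t^{-j}(\ ,\ )$ induces a non-degenerate symmetric form on $F^j(a)/F^{j+1}(a)$, which satisfies (1).

These spaces are finite dimensional, so $N\mapsto N^\perp$ is an order-reversing bijection of the set of submodules of $F^j/F^{j+1}$. If this module is noetherian, it is therefore artinian, and so has finite length.
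\end{proof}

\begin{Lemma}\label{special}
Let $K$ be the fraction field of $S$, and let $\Bbbk$ be an extension of its residue field. Let $M$ be a lattice. For a submodule $N$ of $K\otimes_S M$, put
$$N_S=N\cap M,\qquad \bar N=\Bbbk\otimes_S N_S .$$
Then $\bar N$ is a submodule of $\Bbbk\otimes_SM$ and $\dim_\Bbbk\bar N(a)=\dim_KN(a)$ for all $a$. In particular, $N'\subsetneq N$ implies $\bar N'\subsetneq\bar N$.
\end{Lemma}
\begin{proof}
Clearly $N_S$ is an $\mathcal A_S$-submodule. The quotient $M(a)/N_S(a)$ is torsion free, so $N_S(a)$ is a direct summand of $M(a)$, of rank $\dim_KN(a)$.
\end{proof}

\section{Antispherical Kazhdan--Lusztig polynomials}

In this section $W$ is one of the following Coxeter groups.
\begin{itemize}
\item[(A)] Type $\tilde A_3$. The generators are $s_0,s_1,s_2,s_3$, arranged in a cycle. For $j\in\Z$, let $c(j)\in\{0,1,2,3\}$ be the residue of $j$ modulo $4$.
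\item[(B)] Type $\tilde C_n$ with $n\ge3$. The generators are $s_0,\dots,s_n$, arranged in a line, and $s_0s_1$ and $s_{n-1}s_n$ have order $4$. Let $c$ be the function of period $2n$ with $c(j)=|j|$ for $|j|\le n$.
\end{itemize}
In both cases we put
$$y_j=s_{c(0)}s_{c(1)}\cdots s_{c(j)},\qquad j\ge0 .$$
No braid or commutation relation applies to this word, so it is the unique reduced expression of $y_j$. Let $W_f$ be generated by the $s_i$ with $i\ne0$, and let $\fW$ be the set of minimal length representatives for $W_f\backslash W$. It contains all the $y_j$.

\subsection{A criterion}
We follow the conventions of \cite{So1}. The antispherical module $\mathcal N$ is a right module over the Hecke algebra of $W$. It has a standard basis $N_x=N_eH_x$ and a Kazhdan--Lusztig basis $\uN_y=\sum_x n_{x,y}N_x$, both indexed by $\fW$. We have $n_{y,y}=1$, and $n_{x,y}\in v\mathbb N[v]$ for $x\neq y$; for the positivity see \cite{LW}.

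Let $\mu$ be the function of Kazhdan and Lusztig \cite{KL}, and put $\tmu(x,y)=\mu(x,y)+\mu(y,x)$. For $x,y\in\fW$, the number $\mu(x,y)$ is the coefficient of $v$ in $n_{x,y}$. With $C_s=H_s+v$, we have
\begin{equation}\label{mult}
\uN_xC_s=\begin{cases}(v+v^{-1})\uN_x&\text{if $xs<x$,}\\[2pt]
\sum_{z\in\fW,\ zs<z}\tmu(z,x)\uN_z&\text{if $xs>x$.}\end{cases}
\end{equation}
Define the inverse polynomials by $N_y=\sum_xg_{x,y}\uN_x$.

\begin{Lemma}\label{criterion}
Suppose that $w,y\in\fW$ satisfy
\begin{itemize}
\item[(1)] $\mu(s_0,w)=\mu(w,y)=1$;
\item[(2)] $ys_0<y$ and $g_{s_0,y}\in v^3\Z[v]$.
\end{itemize}
Then $n_{e,y}(1)>0$.
\end{Lemma}
\begin{proof}
The matrices $(n_{x,y})$ and $(g_{x,y})$ are inverse to each other, and are congruent to the identity modulo $v$. Comparing coefficients of $v^2$ gives
$$[v^2]\,n_{s_0,y}+[v^2]\,g_{s_0,y}=\sum_{z\in\fW}\mu(s_0,z)\mu(z,y)\ \geq\ 1 .$$
So $n_{s_0,y}\neq0$. Since $ys_0<y$, the first case of \eqref{mult} gives $n_{e,y}=v\,n_{s_0,y}$. The coefficients of this polynomial are non-negative.
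\end{proof}

\subsection{Strings}
Let $s,t$ be simple reflections such that $st$ has order $m\in\{3,4\}$. An \textit{$\{s,t\}$-string} is a sequence $(xs,xst,\dots)$ or $(xt,xts,\dots)$ with $m-1$ terms, where $x$ is minimal in $x\langle s,t\rangle$. Each term has exactly one of $s,t$ as a right descent. For two strings $(x_i)$ and $(z_j)$, put $a_{ij}=\tmu(x_i,z_j)$ if $x_i$ and $z_j$ have the same right descent in $\{s,t\}$, and put $a_{ij}=0$ otherwise. By \cite[Theorem~4.2]{KL} and \cite[\S10.4]{Lu2},
\begin{align}
a_{ij}&=a_{m-i,m-j},\label{star}\\
a_{12}&=a_{21}=a_{23}=a_{32}\qquad\text{if $m=4$.}\label{four}
\end{align}
We also use that $\tmu(x,xs)=1$ for every $x$ and every simple reflection $s$.

\begin{Lemma}\label{mu}
\begin{itemize}
\item[(1)] In case {\rm(A)}, let $w=s_0s_1s_3s_0$. Then $w\in\fW$ and $\mu(s_0,w)=\mu(w,y_{4\nu})=1$ for all $\nu\ge1$.
\item[(2)] In case {\rm(B)}, let $w=s_0s_1s_2s_0s_1s_0$. Then $w\in\fW$ and $\mu(s_0,w)=\mu(w,y_{4n\nu})=1$ for all $\nu\geq1$.
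\end{itemize}
\end{Lemma}
\begin{proof}
In both cases, the words obtained from the given word for $w$ by commutations admit no braid move, and they all begin with $s_0$. So the word is reduced and $w\in\fW$.

(1) Put $u=s_0s_1s_3=s_0s_3s_1$. The elements $s_0s_1$ and $s_0s_3$ each have a single right descent. Hence $(u,us_0)$ is a string for both $\{s_3,s_0\}$ and $\{s_0,s_1\}$, and $(u,us_2)$ is a string for both $\{s_1,s_2\}$ and $\{s_2,s_3\}$. Let
$$u_j=us_0,\ u,\ us_2,\ u\qquad\text{for } c(j)=0,\ 1,\ 2,\ 3\text{ respectively.}$$
For each $j\ge0$, the elements $u_j$ and $u_{j+1}$ form an $\{s_{c(j)},s_{c(j+1)}\}$-string in some order, and $s_{c(j)}$ is a right descent of $u_j$. The same is true of $y_j$ and $y_{j+1}$. By \eqref{star}, $\tmu(u_j,y_j)$ is independent of $j$. It equals $1$ for $j=1$, since $u_1=y_1s_3$. Now take $j=0$ and $j=4\nu$.

(2) Put $y'=s_0s_1s_0$. Define
$$u_j=y_js_0=y's_{c(2)}\cdots s_{c(j)}\qquad(2\le j\le 2n-2),$$
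and
$$u_1=u_2s_1,\quad u_0=u_1s_0=w,\quad u_{2n-1}=u_{2n-2}s_1,\quad u_{2n}=u_{2n-1}s_0 .$$
For $2\le j\le2n-2$, the words obtained from $y_js_0$ by commutations admit no braid move, so the right descents of $u_j$ are $s_0$ and $s_{c(j)}$. The only right descent of $y'$ is $s_0$. This gives the following strings.
\begin{itemize}
\item If $s_{c(j)}s_{c(j+1)}$ has order $3$, then $y_j,y_{j+1}$ form a string for these two reflections. So do $u_j,u_{j+1}$, in some order, when $1\le j\le 2n-2$.
\item The triples $(u_{n-1},u_n,u_{n+1})$ and $(y_{k-1},y_k,y_{k+1})$ with $c(k)=n$ are $\{s_{n-1},s_n\}$-strings.
\item The triples $(u_2,u_1,u_0)$, $(u_{2n-2},u_{2n-1},u_{2n})$, $(y_0,y_1,y')$ and $(y_{k-1},y_k,y_{k+1})$ with $c(k)=0$, $k>0$, are $\{s_0,s_1\}$-strings.
\end{itemize}
Since $u_2=y's_2=y_2s_0$, equation \eqref{star} gives
$$\tmu(u_0,y_0)=\tmu(u_2,y')=1,\qquad \tmu(u_1,y_1)=\tmu(u_2,y_2)=1 .$$
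The first equality says that $\mu(s_0,w)=1$.

Let $k\geq0$ be a multiple of $2n$. Apply \eqref{star} successively for
$$\{s_1,s_2\},\ \dots,\ \{s_{n-1},s_n\},\ \dots,\ \{s_2,s_1\},$$
running through the $u_j$ first in increasing and then in decreasing order. We get
$$\tmu(u_1,y_{k+1})=\tmu(u_{2n-1},y_{k+2n-1}),\qquad \tmu(u_{2n-1},y_{k+1})=\tmu(u_1,y_{k+2n-1}).$$
If $k>0$, then \eqref{four} for $\{s_0,s_1\}$ gives
$$\tmu(u_{2n-1},y_{k-1})=\tmu(u_{2n-1},y_{k+1}),\qquad \tmu(u_1,y_{k-1})=\tmu(u_1,y_{k+1})=\tmu(u_0,y_k).$$
Starting from $\tmu(u_1,y_1)=1$, induction on $\nu$ now shows that
$$\tmu(u_1,y_{4n\nu-1})=\tmu(u_1,y_{4n\nu+1})=\tmu(w,y_{4n\nu})=1 .\qedhere$$
\end{proof}

\subsection{The subregular quotient}
The elements of $W\setminus\{e\}$ with a unique reduced expression form a two-sided cell \cite[Proposition~3.8]{Lu1}. It contains the simple reflections, so it lies above every cell other than $\{e\}$. Let $\Gamma$ be its intersection with $\fW$. Then the $\uN_z$ with $z\notin\Gamma\cup\{e\}$ span a submodule of $\mathcal N$. Let $\overline{\mathcal N}$ be the quotient, and let $b_x$ be the image of $\uN_x$ for $x\in\Gamma\cup\{e\}$.

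Label each $x\in\Gamma$ by its unique right descent. Call two elements of $\Gamma$ neighbours if they differ by a simple reflection on the right. If $x,z\in\Gamma$ have different labels, then $\tmu(x,z)$ is $1$ for neighbours and $0$ otherwise, by \cite[(2.3.e)]{KL}. So \eqref{mult} gives, for $x\in\Gamma$,
\begin{equation}\label{tree}
b_xC_s=\begin{cases}(v+v^{-1})b_x&\text{if $x$ has label $s$,}\\
\sum_z b_z&\text{otherwise,}\end{cases}
\qquad b_eC_s=\delta_{s,s_0}b_{s_0},
\end{equation}
where $z$ runs over the neighbours of $x$ with label $s$. Write $b_j=b_{y_j}$ for $j\ge0$. Then $g_{s_0,y_j}$ is the coefficient of $b_0$ in the image $\overline N_j$ of $N_{y_j}$, and
$$\overline N_0=b_0-vb_e,\qquad \overline N_{j+1}=\overline N_j\,(C_{s_{c(j+1)}}-v).$$

\begin{Lemma}\label{inverse}
Let $\nu\geq0$.
\begin{itemize}
\item[(1)] In case {\rm(A)}, $g_{s_0,y_{4\nu}}\in v^{2\nu}\Z[v]$.
\item[(2)] In case {\rm(B)}, $g_{s_0,y_{2n\nu}}\in v^{(2n-2)\nu}\Z[v]$.
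\end{itemize}
\end{Lemma}
\begin{proof}
(1) Here $\Gamma$ consists of the $y_j$ and of the elements $s_{c(0)}s_{c(-1)}\cdots s_{c(-j)}$ with $j>0$. Write $b_{-j}$ for the basis vector attached to the latter. Thus $\Gamma$ is the line $\Z$, and the vertex $i$ has label $s_{c(i)}$. Put $\omega(4a+r)=2a+r$ for $a\ge0$ and $0\le r\le3$. We claim that
$$\overline N_j\in(-v)^{j+1}b_e+\sum_{i\le j}v^{\omega(j-i)}\Z[v]\,b_i .$$
This holds for $j=0$. Put $k=j-i$. By \eqref{tree}, the operator $C_{s_{c(j+1)}}-v$ sends $b_i$ to
$$b_{i+1}-vb_i,\qquad -vb_i,\qquad b_{i-1}-vb_i,\qquad v^{-1}b_i$$
according as $k\equiv0,1,2,3\pmod 4$. In the first three cases $\omega(k+1)=\omega(k)+1$. In the third case $\omega(k+2)=\omega(k)$, and in the fourth $\omega(k+1)=\omega(k)-1$. Finally, $b_e$ contributes $(-v)^{j+1}b_0$ when $c(j+1)=0$, and $j+1\geq\omega(j+1)$. The claim follows by induction. Take $j=4\nu$ and $i=0$.

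(2) Here $\Gamma$ consists of the $y_j$, which form a half line, and of $y'=s_0s_1s_0$. The latter has label $s_0$, and its only neighbour is $y_1$. Put $b'=b_{y'}$, and let $E$ be the $\Z[v]$-span of $b_e,b_0,b'$. For $\xi\in E$, let $\kappa(\xi)$ be the sum of the coefficients of $b_0$ and $b'$ in $\xi$, and define
$$\beta_j(\xi)=\kappa(\xi)\sum_{i=1}^{j}(-v)^{j-i}b_i+(-v)^j\xi,\qquad
\xi^\dagger=\kappa(\xi)(b_0+b')-v\,\xi C_{s_0}\in E .$$
Let $s=s_{c(j+1)}$. We claim that
\begin{equation}\label{wave}
\beta_j(\xi)(C_s-v)=\beta_{j+1}(\xi)+\delta_{s,s_0}(-v)^{j-1}\xi^\dagger .
\end{equation}
Only basis vectors with label $s$ occur in $\beta_j(\xi)C_s$. The coefficient of $b_{j+1}$ is $\kappa(\xi)$, and $b_j$ does not have label $s$. If $1\le i<j$ and $b_i$ has label $s$, then its coefficient is
$$\kappa(\xi)(-v)^{j-i}\bigl(-v+(v+v^{-1})-v^{-1}\bigr)=0 .$$
If $s=s_0$, then $j\geq1$ and the remaining terms add up to $(-v)^{j-1}\xi^\dagger$. This proves \eqref{wave}.

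Since $c$ has period $2n$, it follows from \eqref{wave} by induction on $j$ that
$$\overline N_j=\sum_{0\le 2nm\le j}\beta_{j-2nm}(\xi_m),$$
where
$$\xi_0=b_0-vb_e,\qquad \xi_m=\sum_{m'<m}v^{2n(m-m')-2}\,\xi_{m'}^\dagger\quad(m>0).$$
Hence $\xi_m\in v^{(2n-2)m}E$ for all $m$. The coefficient of $b_0$ in $\overline N_{2n\nu}$ is its coefficient in $\sum_{m\le\nu}v^{2n(\nu-m)}\xi_m$, and this is divisible by $v^{(2n-2)\nu}$.
\end{proof}

\begin{Theorem}\label{KL}
We have $n_{e,y}(1)>0$ for infinitely many $y\in\fW$. In case {\rm(A)} this holds for $y=y_{4\nu}$ with $\nu\geq2$, and in case {\rm(B)} for $y=y_{4n\nu}$ with $\nu\geq1$.
\end{Theorem}
\begin{proof}
These elements end in $s_0$. By Lemmas~\ref{mu} and~\ref{inverse}, they satisfy the hypotheses of Lemma~\ref{criterion}.
\end{proof}

\section{Tensor ideals of tilting modules}

\begin{Assumption}\label{cases}
In this section $p>0$, and we are in one of the following cases. Here $V$ is the natural module of $G$.
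\begin{itemize}
\item[(A)] $G=SL_4$ and $X=V\otimes V^*$.
\item[(B)] $G=SO_{2n+1}$ with $n\geq3$, $X=V\otimes V$, and $p\neq2$.
\end{itemize}
\end{Assumption}

Let $\cT_\Bbbk$ be the full subcategory of $G$-modules on the objects $X^{\otimes r}$, $r\geq0$. It is rigid and symmetric. Put $P_\Bbbk(r)=\Hom_G(\one,X^{\otimes r})$.

\subsection{Quantum groups}
Let $R=\Z_p[v]_{(p,v-1)}$. For a commutative $R$-algebra $F$, let $\dot U_F$ be Lusztig's modified quantum group over $F$ with the root system of $G$ \cite{Lu3}. Its finite dimensional modules over $\Bbbk$, with $v=1$, are those of the simply connected cover of $G$. Let $X_F$ be the tensor product of two Weyl modules which deforms $X$. Define $\cT_F$ and $P_F$ as above, using $\dot U_F$ and $X_F$.

Let $\ell$ be a power of $p$. Choose a root of unity $\zeta$ of $p$-power order such that $\zeta^2$ has order $\ell$. We use the $R$-algebras
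$$\cO=\Z_p[\zeta],\qquad K=\mathbb Q_p(\zeta),\qquad S=K[v]_{(v-\zeta)},$$
where $v$ acts as $\zeta$ on the first two. Both $\cO$ and $S$ are discrete valuation rings, with residue fields $\F_p$ and $K$. Write $\Delta_K(\lambda)$ and $T_K(\lambda)$ for the Weyl module and the indecomposable tilting module of highest weight $\lambda$. The $\ell$-dilated affine Weyl group, which governs linkage, is the group $W$ of section~3 in the case with the same letter.

We use the following standard facts.
\begin{itemize}
\item[(T1)] Call a module over $F\in\{R,S\}$ tilting if it has finite filtrations by Weyl modules and by dual Weyl modules. Tensor products of tilting modules are tilting. Morphism spaces between them are free of finite rank and commute with base change. See \cite{APW,AST} and \cite[Chapter~27]{Lu3}.
\item[(T2)] Weyl modules carry symmetric contravariant forms, and a tensor product of contravariant forms is contravariant \cite[\S\S17.1, 19.1]{Lu3}.
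\item[(T3)] The Steinberg module $\Delta_K((\ell-1)\rho)$ is simple, and is projective and injective among finite dimensional modules. A tilting module whose dominant weights lie in the fundamental alcove is a direct sum of simple Weyl modules. See \cite{APW,An2}.
\item[(T4)] For all sufficiently large $\ell$ and all $y\in\fW$,
$$\dim_K\Hom(\one,T_K(y\cdot0))=n_{e,y}(1).$$
This is a case of Soergel's character formula \cite{So1,So2}. For the range of validity of the results on which it rests, see \cite{Ta}.
\end{itemize}

The Weyl modules deforming $V$ and $V^*$ have simple reduction over $\F_p$; in case (B) this uses $p\neq2$. So their contravariant forms are unimodular over $R$, and the $X_R^{\otimes r}$ are tilting. By (T1), $\cT_F$ and $P_F$ are obtained from $\cT_R$ and $P_R$ by base change. By (T2), taking adjoints defines an anti-involution $\sigma$ of $\cT_R$ which fixes all objects.

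\begin{Lemma}\label{summand}
If $\ell$ is sufficiently large, then $T_K(\lambda)$ is a direct summand of some $X_K^{\otimes r}$ for every dominant weight $\lambda$ in the root lattice.
\end{Lemma}
\begin{proof}
These weights form a finitely generated monoid. Let $\lambda_1,\dots,\lambda_k$ be generators. In characteristic zero, $X$ is a faithful self-dual module for the adjoint group. So the simple module of highest weight $\lambda_i$ occurs in some $X^{\otimes r_i}$. For large $\ell$, all dominant weights of these finitely many tensor powers lie in the fundamental alcove. By (T3), $T_K(\lambda_i)$ is then a summand of $X_K^{\otimes r_i}$. Finally, $T_K(\sum m_i\lambda_i)$ is a summand of $\bigotimes_i T_K(\lambda_i)^{\otimes m_i}$, as this is a tilting module of that highest weight.
\end{proof}

\begin{Theorem}\label{quantum}
If $\ell$ is sufficiently large, then $P_K$ is not a noetherian $\cT_K$-module.
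\end{Theorem}
\begin{proof}
The weights $y\cdot0$, $y\in\fW$, are distinct dominant weights in the root lattice. By (T4), Theorem~\ref{KL} and Lemmas~\ref{summand} and~\ref{length}, the module $P_K$ has infinite length. It is therefore enough to check the hypotheses of Proposition~\ref{jantzen} for the lattice $P_S$, with $t=v-\zeta$ and
$$(f,g)=\sigma(g)\circ f\in\End(\one)=S .$$
This form is symmetric and satisfies (1).

For (2), let $Y$ be the Weyl module over $S$ of highest weight $(\ell-1)\rho$, and put $Q=Y\otimes Y^*$. By (T3) and (T1), $Q$ is tilting and $Q_K$ is injective. The space $\Hom(\one,Q)\cong\End(Y)$ is free of rank one, generated by the coevaluation $\eta$. Since modules over $K(v)$ are semisimple, there is $\epsilon\colon Q\to\one$ with $\epsilon\eta\neq0$. Let $h$ be the valuation of $\epsilon\eta$.

Now take $f\in P_S(r)\setminus tP_S(r)$. Its reduction $\one\to X_K^{\otimes r}$ is non-zero, hence injective. As $Q_K$ is injective, the reduction of $\eta$ factors through the reduction of $f$. By (T1) we can lift this factorization to a morphism $\phi\colon X_S^{\otimes r}\to Q$ with $\phi f\equiv\eta \pmod t$. Then $\phi f$ is a unit multiple of $\eta$. So $g=\sigma(\epsilon\phi)$ satisfies $(f,g)=\epsilon\phi f\notin t^{h+1}S$, and $h$ is independent of $f$ and $r$.
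\end{proof}

\subsection{Reduction modulo $p$}

\begin{Theorem}\label{modular}
Under Assumption~\ref{cases}, the module $P_\Bbbk$ has an infinite strictly ascending chain of submodules, defined over $\F_p$. Equivalently, $\cT_\Bbbk$ has such a chain of tensor ideals.
\end{Theorem}
\begin{proof}
Choose $\ell$ as in Theorem~\ref{quantum}, and apply Lemma~\ref{special} to the $\cO$-lattice $P_\cO$. The last statement is Lemma~\ref{ideals}.
\end{proof}

For polynomial identities we need a chain which remains strict after multiplication by a given invariant. The use of Steinberg modules to split morphisms is taken from \cite{Co2}.

\begin{Prop}\label{robust}
In case {\rm(A)}, let $\gamma\in P_\Bbbk(s)$ be non-zero. Then there are submodules $N_1\subset N_2\subset\cdots$ of $P_\Bbbk$ and elements $f_k\in N_{k+1}(r_k)$ such that $f_k\otimes\gamma\notin N_k(r_k+s)$ for all $k$.
\end{Prop}
\begin{proof}
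Let $C$ be the cokernel of $\gamma\colon\one\to X^{\otimes s}$. Choose $m\geq1$ such that $(p^m-1)\rho+\lambda$ is dominant for all weights $\lambda$ of $C^*$, and let $\St$ be the $m$th Steinberg module of $G$. By the tensor identity and Kempf's vanishing theorem \cite{Ja}, $\St\otimes C^*$ has a good filtration. Since $\St$ is a Weyl module,
$$\Ext^1_G(\St\otimes C,\St)=\Ext^1_G(\St,\St\otimes C^*)=0 .$$
So $\id_{\St}\otimes\gamma$ is a split injection. The same is then true of $\id_Z\otimes\gamma$, where $Z=\St^*\otimes\St$.

An indecomposable tilting module whose highest weight is a $p$-regular partition of $d$ is a summand of $V^{\otimes d}$ \cite{Ma}. This applies to $\St$, with the partition $(p^m-1)(3,2,1,0)$. Hence $Z$ is the image of an idempotent $\varepsilon\in\End(X^{\otimes d})$ defined over $\F_p$. Take $\ell$ as in Theorem~\ref{quantum}, and so large that all dominant weights of $X^{\otimes d}$ lie in the fundamental alcove. Since $\cO$ is complete, $\varepsilon$ lifts to an idempotent $\tilde\varepsilon$ over $\cO$. The image of $\tilde\varepsilon$ over $K$ is a direct sum of Weyl modules and has the character of $\St^*\otimes\St$. So it has $\one$ as a direct summand.

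Let $N'\subsetneq N$ be submodules of $P_K$, and choose $a$ with $N'(a)\ne N(a)$. The identity of $X_K^{\otimes a}$ factors through $\tilde\varepsilon\otimes\id$, so this idempotent acts non-trivially on $N(d+a)/N'(d+a)$. It therefore acts non-trivially on the free $\cO$-module $N_\cO(d+a)/N'_\cO(d+a)$, and on its reduction. Thus there is $f\in\bar N(d+a)\setminus\bar N'(d+a)$ with image in $Z\otimes X^{\otimes a}$.

A left inverse of $\id_Z\otimes\gamma$ yields a morphism in $\cT_\Bbbk$ which sends $f\otimes\gamma$ to $f$. So $f\otimes\gamma\notin\bar N'$. Apply this to consecutive terms of an infinite strictly ascending chain in $P_K$.
\end{proof}

\section{Brauer categories and Kauffman categories}

The Brauer category $\cB(\delta)$ has objects $0,1,2,\dots$. Its morphisms are linear combinations of Brauer diagrams, and a closed loop has the value $\delta\in\Bbbk$. It is the cyclotomic Brauer category $\CB(\mathbf u)$ of level one, with $\delta=2u_1+1$. The oriented Brauer category $\OB(\delta)$ is defined in the same way from oriented diagrams, and its objects are the words in $\uparrow,\downarrow$. Both categories are rigid and symmetric. See \cite[\S\S2.2, 6.2]{GRS}.

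We use the first fundamental theorem of invariant theory, in the characteristic free form of De Concini and Procesi \cite{DP}. It says that the natural functors
$$\OB(m)\to\operatorname{Rep}GL_m,\qquad \cB(m)\to\operatorname{Rep}O_m$$
are full, the second under the assumption $p\neq2$.

\subsection{The criterion}

\begin{Theorem}\label{brauer}
Suppose that $p\neq2$ and $\delta\in\Bbbk$. The following are equivalent.
\begin{itemize}
\item[(1)] The Brauer category $\cB(\delta)$ is locally noetherian.
\item[(2)] The tensor ideals of $\cB(\delta)$ satisfy the ascending chain condition.
\item[(3)] Either $p=0$, or $p>0$ and $\delta\notin\F_p$.
\end{itemize}
\end{Theorem}
\begin{proof}
Let $A$ be the algebra of $\cB(\delta)$. By Lemma~\ref{ideals}, (2) says that $A1_0$ is noetherian. So (1) implies (2).

Suppose that (3) fails. Choose $n\geq3$ with $2n+1=\delta$ in $\F_p$, and take case (B) of Assumption~\ref{cases}. We have $O_{2n+1}=G\times\{\pm1\}$, and $-1$ acts trivially on $X$. So the even objects of $\cB(\delta)$ admit a full functor to $\cT_\Bbbk$, sending $2r$ to $X^{\otimes r}$. The module $A1_0$ vanishes on odd objects. Hence the inverse images of the submodules in Theorem~\ref{modular} form an infinite strictly ascending chain in $A1_0$. Thus (2) implies (3).

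It remains to deduce (1) from (3), and this is known. If $p=0$, then by the triangular decomposition each $A1_a$ is finitely generated over the subalgebra spanned by the diagrams without caps. Modules over this subalgebra are modules over the twisted commutative algebra $\Sym(\Sym^2)$, which is noetherian by \cite{NSS}. If $p>0$ and $\delta\notin\F_p$, then $2u_1\notin\F_p$. In this case $A$ is Morita equivalent to $\bigoplus_r\Bbbk S_r$, by \cite[Theorem~6.4(4)]{GRS} in level one; see also \cite{RS}. So each $A1_a$ has finite length.
\end{proof}

\begin{Theorem}\label{oriented}
For every $p>0$, the oriented Brauer category $\OB(4)$ has an infinite strictly ascending chain of tensor ideals. In particular, it is not locally noetherian.
\end{Theorem}
\begin{proof}
Take case (A) of Assumption~\ref{cases}. Scalar matrices act trivially on $X$, so $SL_4$ and $GL_4$ have the same homomorphisms between its tensor powers. We therefore have a full functor to $\cT_\Bbbk$ from the full subcategory of $\OB(4)$ on the words $(\uparrow\downarrow)^r$. A word which receives a non-zero morphism from the empty word is isomorphic to one of these. Now take inverse images of the submodules in Theorem~\ref{modular}, and apply Lemma~\ref{ideals}.
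\end{proof}

\subsection{Other categories}

\begin{Cor}\label{others}
Let $p$ be an odd prime. The following categories are not locally noetherian.
\begin{itemize}
\item[(1)] The admissible cyclotomic Brauer categories $\CB(\mathbf u)$ over $\Bbbk$ with $\mathbf u=(u_1,z_1,-z_1,\dots,z_k,-z_k)$, where $u_1\in\F_p$ and $z_1,\dots,z_k\in\Bbbk$.
\item[(2)] The Kauffman category over the characteristic zero field $K$ whose parameters are those of the natural module of the quantum group of $\mathfrak{so}_{2n+1}$ at $\zeta$. Here $n\geq3$, and the order $\ell$ of $\zeta$ is a sufficiently large power of $p$.
\end{itemize}
\end{Cor}
\begin{proof}
(1) For admissible parameters, the values of the dotted loops depend only on the parity of the level and on the series $\prod_i(1+u_ix)/(1-u_ix)$ \cite{AMR}. Adjoining a pair $z,-z$ to $\mathbf u$ changes neither. So $\cB(2u_1+1)$ is a quotient of $\CB(\mathbf u)$, and Theorem~\ref{brauer} applies.

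(2) The quantum group invariants of tangles \cite{Tu} define a functor from the even objects of the Kauffman category over $R$ to $\cT_R$. Over $\F_p$, tangles act as their underlying Brauer diagrams. So the functor is full over $R$, by \cite{DP} and Nakayama's lemma, and hence over $K$. Now use Theorem~\ref{quantum} as in the proof of Theorem~\ref{brauer}.
\end{proof}

\section{Applications}

In this section $p>0$.

\subsection{The finitary symmetric group}
Let $S_\infty=\bigcup_rS_r$.

\begin{Theorem}\label{sinfty}
The group algebra $\Bbbk S_\infty$ has an infinite strictly ascending chain of two-sided ideals. In particular, it has a two-sided ideal which is not finitely generated.
\end{Theorem}
\begin{proof}
Let $\mathcal I$ be a proper tensor ideal of $\OB(4)$. For $r\geq1$, let $I_r$ be its component in $\End(\uparrow^r)=\Bbbk S_r$. These ideals determine $\mathcal I$, by Lemma~\ref{ideals} and the duality isomorphisms $\End(\uparrow^r)\cong\Hom(\one,\uparrow^r\downarrow^r)$.

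We claim that $I_{r+1}\cap\Bbbk S_r=I_r$. If $f\in I_r$, then $f\otimes\id_\uparrow\in I_{r+1}$. Conversely, any $f\in\Bbbk S_r$ is obtained from $(f\otimes\id_\uparrow)\circ(r,r+1)$ by closing the last strand. So $f\otimes\id_\uparrow\in I_{r+1}$ implies $f\in I_r$.

Thus $I=\bigcup_rI_r$ is a two-sided ideal of $\Bbbk S_\infty$ with $I\cap\Bbbk S_r=I_r$. The map $\mathcal I\mapsto I$ preserves strict inclusions, and we apply it to the chain in Theorem~\ref{oriented}.
\end{proof}

\subsection{Twisted commutative algebras}
Consider a polynomial ring in variables $x_{ij}$, $i,j\geq1$, of one of three kinds. In the \textit{generic} case the variables are independent, and $GL_\infty\times GL_\infty$ acts on the two indices. In the \textit{symmetric} and \textit{skew-symmetric} cases we have $x_{ji}=x_{ij}$ and $x_{ji}=-x_{ij}$ respectively, and $GL_\infty$ acts. A polynomial is \textit{multilinear} if it is a weight vector all of whose weight coordinates are $0$ or $1$. The multilinear parts of the last two rings are the twisted commutative algebras $\Sym(\Sym^2)$ and $\Sym(\bigwedge^2)$.

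\begin{Theorem}\label{tca}
In the generic case for every $p>0$, and in the symmetric and skew-symmetric cases for every odd $p$, the ring $\Bbbk[x_{ij}]$ has an infinite ascending chain of stable ideals. The ideals are generated by multilinear polynomials and their translates, and they have distinct multilinear parts. In particular, $\Sym(\Sym^2)$ and $\Sym(\bigwedge^2)$ are not noetherian for odd $p$.
\end{Theorem}
\begin{proof}
Consider first the symmetric case. The monomials of weight $(1^{2r})$ correspond to the perfect matchings of $\{1,\dots,2r\}$, that is, to the Brauer diagrams $0\to2r$. Let $\mathcal I$ be a tensor ideal of $\cB(\delta)$, and regard $\mathcal I(0,2r)$ as a space of polynomials of weight $(1^{2r})$. These spaces are stable under $S_{2r}$, and multiplication by $x_{2r+1,2r+2}$ maps each into the next.

Let $J$ be the ideal generated by all polynomials obtained from elements of the spaces $\mathcal I(0,2r)$ by substituting for the indices along arbitrary maps $\{1,\dots,2r\}\to\{1,2,\dots\}$. By multilinearity, this is the smallest $GL_\infty$-stable ideal containing these spaces. An element of $J$ of weight $(1^{2r})$ involves only injective substitutions, multiplied by matchings of the remaining indices. So the weight space $J_{(1^{2r})}$ equals $\mathcal I(0,2r)$. Now apply Theorem~\ref{brauer} with any $\delta\in\F_p$.

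In the skew-symmetric case, identify $x_{i_1j_1}\cdots x_{i_rj_r}$ with the corresponding matching multiplied by the sign of the permutation $(i_1,j_1,\dots,i_r,j_r)$. This twists the action of $S_{2r}$ by the sign character and is compatible with multiplication by $x_{2r+1,2r+2}$. So the same proof applies.

In the generic case, identify $x_{1,\pi(1)}\cdots x_{r,\pi(r)}$ with $\pi\in S_r$. Then argue in the same way with the ideals $I_r$ from the proof of Theorem~\ref{sinfty}.
\end{proof}

\subsection{Multilinear identities}
A \textit{T-ideal} of the free associative algebra on countably many variables is an ideal stable under all endomorphisms. The following result holds with or without a unit.

\begin{Theorem}\label{specht}
There are multilinear polynomials $F_1,F_2,\dots$ such that no $F_k$ lies in the T-ideal generated by $F_1,\dots,F_{k-1}$ and the multilinear identities of $M_4(\Bbbk)$. In particular, the system of multilinear identities $F_k=0$, $k\geq1$, has no finite basis.
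\end{Theorem}
\begin{proof}
Take case (A) of Assumption~\ref{cases}, so that $X=M_4(\Bbbk)$. Using the trace form, identify $P_\Bbbk(r)$ with the space of conjugation invariant $r$-linear forms on $X$. Then a submodule is a family of subspaces stable under composition with all equivariant linear maps $X^{\otimes r'}\to X^{\otimes r}$. By \cite{DP}, $P_\Bbbk(r)$ is spanned by the forms $\tr_\pi$, $\pi\in S_r$. Here $\tr_\pi$ is a product of traces of monomials, with one factor for each cycle of $\pi$.

For a multilinear polynomial $F(x_1,\dots,x_r)$, put
$$\langle F\rangle=\tr(x_0F)\in P_\Bbbk(r+1).$$
Let $N$ be a submodule of $P_\Bbbk$. Matrix multiplication and the unit are equivariant. So the multilinear $F$ with $\langle F\rangle\in N$ are stable under renaming variables, under replacing a variable by a product of new variables or by $1$, and under left and right multiplication by a new variable. The multilinear part of a T-ideal with multilinear generators is spanned by the results of these operations. Hence every multilinear consequence $F'$ of such polynomials again satisfies $\langle F'\rangle\in N$. Note that $\langle F\rangle=0$ if $F$ is an identity of $M_4(\Bbbk)$.

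Next we remove traces, by Razmyslov's method \cite{Ra}. Let
$$D=\sum_{\pi\in S_{16}}\sgn(\pi)\,t_0\,x_{\pi(1)}\,t_1\cdots x_{\pi(16)}\,t_{16}$$
be the Capelli polynomial. Substituting matrix units shows that $\langle D\rangle\neq0$. Let $D'$ be any multilinear polynomial whose values on $X$ are alternating in $x_1,\dots,x_{16}$. Since $\dim X=16$ and the operator $x\mapsto axb$ has trace $\tr(a)\tr(b)$, we have
\begin{equation}\label{absorb}
\tr(a)\tr(b)\,D'=\sum_{i=1}^{16}D'\big|_{x_i\mapsto ax_ib}
\end{equation}
on $X$. If $a$ and $b$ are multilinear monomials in disjoint sets of new variables, then the right hand side is again a polynomial of the same kind as $D'$. By induction, the product of $D$ with an even number of traces of monomials in distinct new variables agrees on $X$ with an ordinary multilinear polynomial.

To correct the parity, we use that the antisymmetrizer of $S_5$ vanishes on $V^{\otimes5}$. This gives
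$$\theta:=\sum_{\pi\in S_5\ \mathrm{even}}\tr_\pi=\sum_{\pi\in S_5\ \mathrm{odd}}\tr_\pi\ \in P_\Bbbk(5).$$
Let $e_1,\dots,e_4$ be a basis of $V$. The sum of the even permutations sends $e_1\otimes e_1\otimes e_2\otimes e_3\otimes e_4$ to a sum of $60$ distinct basis vectors, so $\theta\neq0$. Each term of the first expression for $\theta$ has an odd number of factors, and each term of the second has an even number. So for every $f\in P_\Bbbk(r)$, the form $f\otimes\theta$ is a linear combination of products of an even number of traces. By \eqref{absorb}, $f\otimes\theta\otimes\langle D\rangle$ equals $\langle F\rangle$, up to the order of the variables, for some multilinear polynomial $F$.

Apply Proposition~\ref{robust} to $\gamma=\theta\otimes\langle D\rangle\neq0$, and choose $F_k$ with $\langle F_k\rangle=f_k\otimes\gamma$. Then $\langle F_j\rangle\in N_{j+1}\subseteq N_k$ for $j<k$, whereas $\langle F_k\rangle\notin N_k$. By the second paragraph, $F_k$ is not in the stated T-ideal.
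\end{proof}

\begin{rem}
All the chains in this section, and the elements $f_k$ and $F_k$, are defined over $\F_p$. So Theorems~\ref{sinfty} and~\ref{specht}, and the last statement of Theorem~\ref{tca}, hold over every field of characteristic $p$. Taking inverse images, the corresponding chain conditions also fail over $\Z$.
\end{rem}

\begin{thebibliography}{GRS2}

\bibitem[An1]{An1} H.~H. Andersen, Filtrations and tilting modules, \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{30} (1997), 353--366.

\bibitem[An2]{An2} H.~H. Andersen, The strong linkage principle for quantum groups at roots of $1$, \textit{J. Algebra} \textbf{260} (2003), 2--15.

\bibitem[APW]{APW} H.~H. Andersen, P.~Polo and K.~Wen, Representations of quantum algebras, \textit{Invent. Math.} \textbf{104} (1991), 1--59.

\bibitem[AST]{AST} H.~H. Andersen, C.~Stroppel and D.~Tubbenhauer, Cellular structures using $U_q$-tilting modules, \textit{Pacific J. Math.} \textbf{292} (2018), 21--59.

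\bibitem[AMR]{AMR} S.~Ariki, A.~Mathas and H.~Rui, Cyclotomic Nazarov--Wenzl algebras, \textit{Nagoya Math. J.} \textbf{182} (2006), 47--134.

\bibitem[BK]{BK} A.~Baranov and A.~Kleshchev, Maximal ideals of modular group algebras of the finitary symmetric and alternating groups, \textit{Trans. Amer. Math. Soc.} \textbf{351} (1999), 595--617.

\bibitem[Be]{Be} A.~Ya. Belov, On non-Specht varieties, \textit{Fundam. Prikl. Mat.} \textbf{5} (1999), 47--66.

\bibitem[BSW]{BSW} J.~Brundan, A.~Savage and B.~Webster, Brauer and iquantum categorification, arXiv:2610.25922.

\bibitem[BS]{BS} J.~Brundan and C.~Stroppel, Semi-infinite highest weight categories, \textit{Mem. Amer. Math. Soc.} \textbf{293} (2024).

\bibitem[Co1]{Co1} K.~Coulembier, Tensor ideals, Deligne categories and invariant theory, \textit{Selecta Math.} \textbf{24} (2018), 4659--4710.

\bibitem[Co2]{Co2} K.~Coulembier, Monoidal abelian envelopes, \textit{Compos. Math.} \textbf{157} (2021), 1584--1609.

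\bibitem[Co3]{Co3} K.~Coulembier, Maximal ideals in the finitary symmetric group algebra in characteristic two, arXiv:2608.18782.

\bibitem[CEO]{CEO} K.~Coulembier, P.~Etingof and V.~Ostrik, Tensor ideals of abelian type and quantum groups, preprint, 2025.

\bibitem[DP]{DP} C.~De Concini and C.~Procesi, A characteristic free approach to invariant theory, \textit{Adv. Math.} \textbf{21} (1976), 330--354.

\bibitem[Dr]{Dr} J.~Draisma, Topological noetherianity of polynomial functors, \textit{J. Amer. Math. Soc.} \textbf{32} (2019), 691--707.

\bibitem[FL]{FL} E.~Formanek and J.~Lawrence, The group algebra of the infinite symmetric group, \textit{Israel J. Math.} \textbf{23} (1976), 325--331.

\bibitem[Ga]{Ga} K.~Ganapathy, Non-noetherian GL-algebras in characteristic two, preprint, 2024.

\bibitem[GRS]{GRS} M.~Gao, H.~Rui and L.~Song, Representations of weakly triangular categories, \textit{J. Algebra} \textbf{614} (2023). Numbering refers to the arXiv version of December 2020.

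\bibitem[GRS2]{GRS2} M.~Gao, H.~Rui and L.~Song, Affine and cyclotomic Brauer categorification via $\imath$-Kac--Moody $2$-categories: the half-integral type AIII case, arXiv:2609.07018.

\bibitem[Gr]{Gr} A.~V. Grishin, Examples of T-spaces and T-ideals of characteristic $2$ without the finite basis property, \textit{Fundam. Prikl. Mat.} \textbf{5} (1999), 101--118.

\bibitem[Ja]{Ja} J.~C. Jantzen, \textit{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, Representations of Coxeter groups and Hecke algebras, \textit{Invent. Math.} \textbf{53} (1979), 165--184.

\bibitem[Ke]{Ke} A.~R. Kemer, \textit{Ideals of identities of associative algebras}, Amer. Math. Soc., 1991.

\bibitem[LW]{LW} N.~Libedinsky and G.~Williamson, The anti-spherical category, \textit{Adv. Math.} \textbf{405} (2022), 108509.

\bibitem[Lu1]{Lu1} G.~Lusztig, Some examples of square integrable representations of semisimple $p$-adic groups, \textit{Trans. Amer. Math. Soc.} \textbf{277} (1983), 623--653.

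\bibitem[Lu2]{Lu2} G.~Lusztig, Cells in affine Weyl groups, \textit{Adv. Stud. Pure Math.} \textbf{6} (1985), 255--287.

\bibitem[Lu3]{Lu3} G.~Lusztig, \textit{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Lu4]{Lu4} G.~Lusztig, Nonlocal finiteness of a $W$-graph, \textit{Represent. Theory} \textbf{1} (1997), 25--30.

\bibitem[Ma]{Ma} O.~Mathieu, Tilting modules and their applications, \textit{Adv. Stud. Pure Math.} \textbf{26} (2000), 145--212.

\bibitem[NSS]{NSS} R.~Nagpal, S.~Sam and A.~Snowden, Noetherianity of some degree two twisted commutative algebras, \textit{Selecta Math.} \textbf{22} (2016), 913--937.

\bibitem[Ra]{Ra} Yu.~P. Razmyslov, \textit{Identities of algebras and their representations}, Amer. Math. Soc., 1994.

\bibitem[RS]{RS} H.~Rui and L.~Song, Representations of Brauer category and categorification of a type $B$ Lie algebra, \textit{J. Algebra} \textbf{557} (2020), 1--36.

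\bibitem[SS]{SS} S.~Sam and A.~Snowden, The representation theory of Brauer categories I: triangular categories, \textit{Appl. Categ. Structures} \textbf{30} (2022), 1203--1256.

\bibitem[Sh]{Sh} V.~V. Shchigolev, Examples of infinitely based T-ideals, \textit{Fundam. Prikl. Mat.} \textbf{5} (1999), 307--312.

\bibitem[So1]{So1} W.~Soergel, Kazhdan--Lusztig polynomials and a combinatoric for tilting modules, \textit{Represent. Theory} \textbf{1} (1997), 83--114.

\bibitem[So2]{So2} W.~Soergel, Character formulas for tilting modules over Kac--Moody algebras, \textit{Represent. Theory} \textbf{2} (1998), 432--448.

\bibitem[Ta]{Ta} T.~Tanisaki, Character formulas of Kazhdan--Lusztig type, \textit{Fields Inst. Commun.} \textbf{40} (2004), 261--276.

\bibitem[Tu]{Tu} V.~G. Turaev, Operator invariants of tangles, and $R$-matrices, \textit{Math. USSR Izv.} \textbf{35} (1990), 411--444.

\bibitem[Za]{Za} A.~E. Zalesskii, Modular group rings of the finitary symmetric group, \textit{Israel J. Math.} \textbf{96} (1996), 609--621.

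\end{thebibliography}
\end{document}
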